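# Band edge localization for random Dirac operators with arbitrary single-site distribution

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove exponential and strong dynamical localization at band edges of continuum random Dirac operators, in every dimension and for every non-degenerate compactly supported coupling distribution. This includes Bernoulli impurities in graphene antidot lattices. For general first-order elliptic systems we prove the same for Hölder continuous distributions. This removes both the absolute continuity and the edge-decay hypothesis from the theorem of Barbaroux, Cornean and Zalczer. The main tool is a new anti-concentration inequality, which removes, for these operators, the Bourgain–Kenig restriction on the exponent in quantitative unique continuation.

## 1. Results

### The model

On $L^2(\mathbb R^d;\mathbb C^n)$, with domain $H^1$, consider
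$$H_\omega=H_0+\sum_{i\in\mathbb Z^d}\lambda_iu_i,\qquad H_0=SD_0S+V_0,\qquad u_i=u(\cdot-i-\xi_i).$$
Our standing assumptions are as follows.

* $D_0=\sigma\cdot(-\mathrm i\nabla)$ is elliptic, with constant Hermitian matrices $\sigma_j$.
* $S$ and $V_0$ are $\mathbb Z^d$-periodic Hermitian matrix functions. $V_0$ is bounded, and $S$ is Lipschitz and uniformly positive definite.
* $u\ge0$ is a bounded measurable matrix function supported in $[-2,2]^d$.
* All $\lambda_i,\xi_i$ are independent. The $\xi_i$ have a common law with support $\Xi\subset[-\frac12,\frac12]^d$. The $\lambda_i$ have a common law $\mu$ whose support has convex hull $[\lambda_-,\lambda_+]$, with $\lambda_-<\lambda_+$.

Let $\Sigma$ be the almost sure spectrum. A configuration is *admissible* if $\lambda_i\in[\lambda_-,\lambda_+]$ and $\xi_i\in\Xi$ for all $i$. Let $\widehat\Sigma$ be the closure of the union of the spectra of all admissible configurations. A *band edge* is an endpoint of a gap of $\widehat\Sigma$.

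By the standard support theorem ([KM], [BCZ, §2]), every configuration in $(\operatorname{supp}\mu\times\Xi)^{\mathbb Z^d}$ has its spectrum in $\Sigma$. Thus $\widehat\Sigma=\Sigma$ when $\operatorname{supp}\mu$ is an interval.

### Previous results

Barbaroux, Cornean and Zalczer [BCZ, Theorems 2.10, 2.11] proved exponential and dynamical localization at band edges lying in a gap of $H_0$. They assume that $\mu$ has a bounded density, that its support is an interval, and that
$$\mu\{\lambda:|\lambda-\lambda_\pm|<\varepsilon\}\le\varepsilon^{d/2+b}\quad\text{for some }b>0. \tag{1}$$
For $d\ge2$ this excludes even the uniform distribution. To my knowledge it is the best localization theorem for this model in $d\ge2$. The later results [Z, BZ] concern one-dimensional and quasi-one-dimensional Dirac operators. For Schrödinger operators with regular $\mu$, Seelmann and Täufer [ST] proved localization at internal edges without (1) and without hypotheses on the Floquet eigenvalues.

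For Bernoulli Schrödinger operators, localization at the bottom of the spectrum in the continuum is due to Bourgain and Kenig [BK]. Germinet and Klein [GK] treated general $\mu$. The lattice problem was solved in [DS] for $d=2$, in [LZ] for $d=3$, and by Li, Liu and Zhang [LLZ] in all dimensions.

These proofs use Sperner-type bounds. They require a unique continuation lower bound $\exp(-R^a)$ with $a<(1+\sqrt3)/2$; see the introductions of [GK] and [LLZ]. For Dirac operators with bounded matrix potentials the exponent is $2$, up to logarithms, and this is sharp [C, DFR]. That method therefore does not apply to our model.

### The new result

Let $P_\omega$ be the spectral measure of $H_\omega$, and let $\chi_x$ be the indicator of the unit cell centered at $x\in\mathbb Z^d$.

**Theorem.** *Let $d\ge1$ and let $E_*$ be a band edge. Assume one of the following.*

**(A)** *$\sigma_j\sigma_k+\sigma_k\sigma_j=2\delta_{jk}$, and $u\ge cI_n$ on some ball, with $c>0$. The law $\mu$ is arbitrary.*

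**(B)** *$E_*\notin\sigma(H_0)$, and $\sup_t\mu([t,t+\varepsilon])\le C\varepsilon^\kappa$ for some $\kappa>0$ and all $\varepsilon>0$.*

*Then $E_*\in\Sigma$, and there are an open interval $I\ni E_*$ and constants $c,C,\zeta>0$ such that:*

1. *Almost surely $H_\omega$ has pure point spectrum in $I$, and each eigenfunction with eigenvalue in $I$ satisfies $\|\chi_x\psi\|\le C_\psi e^{-c|x|}$.*
2. *For all $x,y\in\mathbb Z^d$, with the supremum taken over Borel functions,*
$$\mathbb E\sup_{|f|\le1}\|\chi_xf(H_\omega)P_\omega(I)\chi_y\|_{\rm HS}^2\le Ce^{-|x-y|^\zeta}.$$
*In particular, $\mathbb E\sup_t\||x|^re^{-\mathrm itH_\omega}P_\omega(I)\psi\|^2<\infty$ for all $r>0$ and all compactly supported $\psi\in L^2$.*
3. *For each interval $\Delta\subset I$ of length $\varepsilon\le\frac12$, we have $\mathbb E\operatorname{tr}(\chi_0P_\omega(\Delta)\chi_0)\le Ce^{-|\log\varepsilon|^\zeta}$. In particular, $E_*$ is not isolated in $\Sigma$.*

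Case (B) contains the setting of [BCZ], with neither (1) nor absolute continuity.

Case (A) covers Bernoulli couplings. For example, let $H_0$ be a massive Dirac operator or a gapped antidot Hamiltonian. Suppose all admissible potentials have norm at most some number smaller than half the width of its gap. Then a gap persists in $\widehat\Sigma$, and (A) gives localization at both of its edges.

I make no claim about atomic laws for non-Dirac systems, or about gaps of $\Sigma$ that are not gaps of $\widehat\Sigma$. The exponents below are not optimized.

### Method

We use multiscale analysis [FS, vDK], free sites [B, BK], and a Bernoulli decomposition in the spirit of [AGKW]. The idea of reducing a count of resonant eigenvalues step by step appears in [I, LSZ]. There are three new ingredients:

* a double counting of edges of the discrete cube, which replaces Sperner's lemma (§3);
* an initial estimate that needs neither Lifshitz tails nor (1) (§4);
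* a proof that each shell of free sites has much more influence on an eigenvalue than all later shells together (§5).

## 2. Preliminaries

Distances are measured in the sup norm. Let $\Lambda_r(p)$ be the union of the unit cells centered at lattice points $q$ with $|q-p|\le r$, and put $\Lambda_r=\Lambda_r(0)$. Thus $u_i$ is supported in $\Lambda_2(i)$. Write
$$\|\psi\|_{p,r}=\|\psi\|_{L^2(\Lambda_r(p))},\qquad \|\psi\|_p=\|\psi\|_{p,0},\qquad \langle W\rangle=\langle\psi,W\psi\rangle .$$
Constants $c,C$ depend only on the model and on $E_*$. Fix $c_0>0$ such that two independent samples of $\mu$ differ by at least $c_0$ with positive probability.

For a scalar Lipschitz function $\theta$, the commutator $[H_\omega,\theta]=-\mathrm iS(\sigma\cdot\nabla\theta)S$ is bounded.

We often iterate an inequality of the form $\|\psi\|_p\le K+e^{-1}\max_{|q-p|\le r}\|\psi\|_q$. After $k$ steps it gives $\|\psi\|_p\le2K+e^{-k}\max_{|q-p|\le kr}\|\psi\|_q$.

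**The edge.** Replacing $H_\omega$ by $-H_\omega$ if necessary, assume $(E_*,E_*+4\gamma)\cap\widehat\Sigma=\emptyset$, with $0<\gamma\le1$. In case (B), also take $4\gamma\le\operatorname{dist}(E_*,\sigma(H_0))$. Put $I_0=[E_*-\gamma,E_*+\gamma]$.

Raise all couplings of an admissible configuration linearly to $\lambda_+$. The resolvent $\mathcal R=(E_*+2\gamma-H)^{-1}$ has derivative $\mathcal R\dot H\mathcal R\ge0$. So the highest spectral point below $E_*+2\gamma$ does not decrease. The final configuration has its spectrum in the closed set $\Sigma$. Hence $E_*\in\Sigma$.

**Tori.** Let $\mathbb T_L=\mathbb R^d/(2L+1)\mathbb Z^d$. Let $H^L$ be the operator on $\mathbb T_L$ obtained by periodizing the variables with $|i|\le L$. It agrees with $H_\omega$ on $\Lambda_{L-2}$ and has compact resolvent. For admissible configurations $\sigma(H^L)\subset\widehat\Sigma$, because cutting off a periodic eigenfunction gives a Weyl sequence. Likewise, the spectrum of $H_0$ on the torus lies in $\sigma(H_0)$.

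Call $H^L+V$ *allowed* if the configuration is admissible and $V$ is a Hermitian potential with $\|V\|\le\gamma$. An allowed operator has no spectrum in $(E_*+\gamma,E_*+3\gamma)$. Denote its eigenvalues below this interval by $E_1\ge E_2\ge\cdots$.

By analytic perturbation theory, each $E_k$ is continuous and piecewise analytic along segments of allowed operators. Its derivative is $\langle\dot H\rangle$ for some normalized eigenfunction. In particular, $E_k$ is nondecreasing in the potential.

We use the Birman–Schwinger principle in the following form. If $E\notin\sigma(H)$ and $Z$ is bounded, then
$$\dim\ker(H+sZ^*Z-E)=\dim\ker\big(1+sZ(H-E)^{-1}Z^*\big). \tag{2}$$
On the torus, compactness shows that this dimension is nonzero only for isolated $s$. By monotonicity, each $E_k$ then equals $E$ at most once along such a line.

**Lemma 1.** *Let $H$ be $H_\omega$ or an allowed operator, and let $P=1_{I_0}(H)$. Then $\|\chi_pP\|_{\rm HS}\le C$.*

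*Proof.* Take smooth cutoffs $\theta_0,\dots,\theta_d$ supported in $\Lambda_1(p)$, with $\theta_0\chi_p=\chi_p$ and $\theta_{k+1}=1$ on $\operatorname{supp}\theta_k$. Then
$$\theta_kP=\theta_{k+1}(H-\mathrm i)^{-1}\Big(\theta_k\,(\theta_{k+1}P)\,(H-\mathrm i)P+[H,\theta_k]\,(\theta_{k+1}P)\Big).$$
By ellipticity, $\theta_{k+1}(H-\mathrm i)^{-1}$ maps boundedly into $H^1_0$ of a fixed cube. Its Schatten $2d$-norm is therefore bounded. Apply Hölder's inequality $d$ times. ∎

The next lemma uses the classical polar-coordinate Carleman method; compare [J, DFR].

**Lemma 2.** *Assume (A). There is $R_0$ such that every eigenfunction $\psi$ of an allowed operator, with eigenvalue in $I_0$, satisfies*
$$\|\psi\|_p\le e^{R^3\tau}\|u_i^{1/2}\psi\|+e^{-\tau}\max_{|q-p|\le R^2}\|\psi\|_q \tag{3}$$
*whenever $R\ge R_0$, $|i-p|\le R$ and $\tau\ge1$.*

*Proof.* Let $r=e^t$ be the Euclidean radius. The anticommutation relations give
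$$(\sigma\cdot x)(\sigma\cdot\nabla)=\partial_t+\mathcal L,\qquad \mathcal L=\sum_{j<k}\sigma_j\sigma_k(x_j\partial_k-x_k\partial_j),$$
and $\mathcal L$ is symmetric on the unit sphere.

For $\phi\in C_c^\infty(\mathbb R^d\setminus\{0\})$, put $f(t)=(\frac d2-1-s)t+ae^{2t}$ and $v=e^f\phi$. In $L^2(dt\,d\Omega)$ we have
$$\|(\partial_t+\mathcal L-f')v\|^2\ge2\operatorname{Re}\langle\partial_tv,(\mathcal L-f')v\rangle=\int f''|v|^2 .$$
Since $f''=4ar^2$, this says that in $L^2(\mathbb R^d)$,
$$2\sqrt a\,\|r^{-s}e^{ar^2}\phi\|\le\|r^{-s}e^{ar^2}D_0\phi\|. \tag{4}$$
By density, (4) holds for $H^1$ functions with compact support away from $0$.

Lift $\psi$ to $\mathbb R^d$. Then $|D_0(S\psi)|\le C_0|S\psi|$. Center the coordinates at a ball $B_{r_0}$ of fixed radius on which $u_i\ge c$. The cell of $p$ lies in $B_{R'}$, where $R'=2\sqrt dR$.

Choose a cutoff $\theta$ equal to $1$ for $r_0\le r\le eR'$ and supported in $r_0/2\le r\le eR'+1$. Apply (4) to $\theta S\psi$ with $a=C_0^2$, and absorb the term $\theta D_0(S\psi)$. For $s\ge0$ we obtain
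$$\|\psi\|_{L^2(B_{R'})}\le e^{CR^2}\Big((2R'/r_0)^s\|\psi\|_{L^2(B_{r_0})}+e^{-s}\|\psi\|_{L^2(B_{eR'+1})}\Big).$$
Take $s=\tau+C'R^2$ with $C'$ large. ∎

Suppose that $\|\psi\|=1$ and that $p_0$ maximizes $\|\psi\|_p$. Taking $\tau=1$ in (3) gives
$$\|u_i^{1/2}\psi\|\ge\tfrac12(2L+1)^{-d/2}e^{-R^3}\qquad\text{for }|i-p_0|\le R. \tag{5}$$

## 3. Anti-concentration

Let $g\in(0,1]$ be so small that all couplings in $[\lambda_--g,\lambda_++g]$ give allowed operators. Let $T_1\supset\dots\supset T_{J+1}$ be nonempty sets of sites of $\mathbb T_L$, and put $W_j=\sum_{i\in T_j}u_i$.

Freeze all variables except the couplings in $T_1$. Write $H(t)$ for the resulting operator, where $t\in Q=[\lambda_--g,\lambda_++g]^{T_1}$.

Let $x=(x_i)_{i\in T_1}$ have independent coordinates. Each $x_i$ is uniform on two points of $[\lambda_-,\lambda_+]$ at distance at least $c_0$; the two points may depend on $i$.

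**Proposition 3.** *There is $c_1>0$, depending only on $c_0$ and $\lambda_\pm$, with the following property. Let $N$ divide $J$, let $0<\eta\le\varepsilon^2$, and let $|T_1|\varepsilon\le c_1g$. Suppose that for every $t\in Q$:*

* *$H(t)$ has at most $N$ eigenvalues, counted with multiplicity, in $[E-\varepsilon,E+\varepsilon]\subset I_0$;*
* *each corresponding normalized eigenfunction satisfies*
$$\langle W_1\rangle\le\varepsilon^2,\qquad\langle W_{j+1}\rangle\le\varepsilon\langle W_j\rangle\quad(1\le j\le J),\qquad\langle W_{J+1}\rangle\ge\eta. \tag{6}$$

*Then*
$$\mathbb P\big(\operatorname{dist}(E,\sigma(H(x)))\le g\eta/2\big)\le N\exp(-c_1g^4J/N^2).$$

*Proof.* Choose $E'$ with $|E'-E|<g\eta/2$ that is not an eigenvalue for any of the finitely many values of $x$.

Call an index $k$ *relevant* if $|E_k(t)-E'|\le\varepsilon^2$ for some $t\in Q$. By the first bound in (6), a relevant $E_k$ varies by at most $C\varepsilon^2$ and stays in $[E-\varepsilon,E+\varepsilon]$ throughout $Q$. So there are at most $N$ relevant indices, and (6) applies to them everywhere in $Q$.

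Define
$$\mathcal U_j(x)=\{k:\ E_k(t)=E'\text{ for some }t\in Q\text{ that agrees with }x\text{ outside }T_j\}.$$
These sets decrease with $j$, and $|\mathcal U_1|\le N$. The set $\mathcal U_j$ depends only on the coordinates outside $T_j$.

Suppose $\mathcal U_{J+1}(x)=\emptyset$. Shifting all coordinates in $T_{J+1}$ by $\pm g$ moves each relevant eigenvalue by at least $g\eta$ in the corresponding direction, without crossing $E'$. Hence $\operatorname{dist}(E',\sigma(H(x)))\ge g\eta$. So it suffices to prove the following.

**Claim.** *Condition on the coordinates outside $T_j$. If $\mathcal U_j\ne\emptyset$, then $\mathcal U_{j+1}\neq\mathcal U_j$ with probability at least $c_1g^4/N$.*

Indeed, divide the $J$ steps into $N$ equal blocks. If $\mathcal U_{J+1}\ne\emptyset$, some block contains no strict decrease. By the Claim this has probability at most $N(1-c_1g^4/N)^{J/N}$.

To prove the Claim, regard $x$ and $t$ as vectors indexed by $T=T_j$. Let $\mathcal A$ be the set of vertices $x$ of the discrete cube for which $\mathcal U_{j+1}(x)=\mathcal U_j$. Let $x^i$ denote $x$ with coordinate $i$ flipped. Put
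$$\mathcal K=\bigoplus_{i\in T}L^2(\mathbb T_L;\mathbb C^n),\qquad U\psi=(u_i^{1/2}\psi)_{i\in T},\qquad X(t)=U(H(t)-E')^{-1}U^*.$$
Let $P_i$ be the coordinate projections of $\mathcal K$. Identify $\tau\in\mathbb R^T$ with $\sum\tau_iP_i$, and scalars with constant vectors. Then $H(t+\tau)=H(t)+U^*\tau U$.

*Step 1: a unit vector for each $x\in\mathcal A$.* Put $\varepsilon'=(\lambda_+-\lambda_-+2)\varepsilon$. If $c_1$ is small, then $\varepsilon'\le g/2$.

Let $x\in\mathcal A$ and $k\in\mathcal U_j$. There is $z$ agreeing with $x$ outside $T_{j+1}$ such that $E_k(z)=E'$. Along the segment from $z$ to $x+\varepsilon'$, the derivative of $E_k$ is at least
$$\varepsilon'\langle W_j\rangle-(\lambda_+-\lambda_-+1)\langle W_{j+1}\rangle>0.$$
The same argument applies in the other direction, so
$$E_k(x-\varepsilon')<E'<E_k(x+\varepsilon')\qquad(x\in\mathcal A,\ k\in\mathcal U_j). \tag{7}$$
For each $x\in\mathcal A$ we can therefore fix $s_x$ and $\psi_x$ with
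$$|s_x|<\varepsilon',\qquad H(x+s_x)\psi_x=E'\psi_x,\qquad v_x:=U\psi_x,\qquad\|v_x\|=1.$$
The normalization is possible by the last bound in (6).

*Step 2: edges inside $\mathcal A$.* We show that
$$x,x^i\in\mathcal A\quad\Longrightarrow\quad\|P_iv_x\|^2\le C\varepsilon/g. \tag{8}$$
Suppose the flip raises $x_i$ by $d_i\ge c_0$. By (7) and monotonicity, $E'\notin\sigma(H(t))$ for every $t$ in the box with $t\le x^i-\varepsilon'$. Here we also use that eigenvalues with index outside $\mathcal U_j$ never equal $E'$.

Put $X=X(x-\varepsilon')$. Apply (2) on the segments from $x-\varepsilon'$ to $x^i-\varepsilon'$ and from $x-\varepsilon'$ to $x-\varepsilon'-g/2$. This gives
$$P_iXP_i\ge-1/d_i,\qquad X\le2/g.$$
The equation for $\psi_x$ gives $Xv_x=-(s_x+\varepsilon')^{-1}v_x$. Therefore
$$X\le\frac2g-\frac1{2\varepsilon'}|v_x\rangle\langle v_x|.$$
Testing on $P_iv_x$ yields $\|P_iv_x\|^2\le2\varepsilon'(2/g+1/d_i)$. If the flip lowers $x_i$, use $-X(x+\varepsilon')$ in the same way. This proves (8).

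*Step 3: edges arriving at a vertex.* We show that for every vertex $y$,
$$\sum_{i:\,y^i\in\mathcal A}\|P_iv_{y^i}\|^2\le CN/g^4. \tag{9}$$
Put $X=X(y)$. Let $Z$ be the set of indices of the nonzero terms for which the flip raises $y_i$, say by $d_i$. The terms for which the flip lowers $y_i$ are treated identically, with $-X$ in place of $X$.

Let $\Pi$ be the spectral projection $1(|X|\ge1/g)$, and put $X'=(1-\Pi)X$. Then $\|X'\|\le1/g$. Applying (2) on the segment from $y-g$ to $y+g$ shows that $\operatorname{rank}\Pi\le N$.

Let $\tau=\sum_{i\in Z}(d_i+g)P_i$, acting on $\mathcal K_Z=\bigoplus_{i\in Z}P_i\mathcal K$. The point $y+\tau$ lies in the box. By (2), the operator $\tau^{1/2}X\tau^{1/2}$ has at most $N$ eigenvalues $\le-1$.

Consequently there is a closed subspace of $\mathcal K_Z$, of codimension at most $2N$, on which $\Pi$ vanishes and the form of $X'+\tau^{-1}$ is nonnegative. Let $\Pi'$ be the projection onto its orthogonal complement in $\mathcal K_Z$. The form has norm at most $2/g$. So every unit vector $e\in\mathcal K_Z$ satisfies
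$$\|\Pi e\|\le\|\Pi'e\|,\qquad-\langle e,X'e\rangle\le\langle e,\tau^{-1}e\rangle+\frac4g\|\Pi'e\|. \tag{10}$$

Fix $i\in Z$. Write $v=v_{y^i}$, $s=s_{y^i}$ and $P_iv=b_ie_i$, where $\|e_i\|=1$ and $0<b_i\le1$. The eigenvalue equation gives $v=-X(d_iP_i+s)v$, and hence
$$v=\Pi v-X'(d_iP_i+s)v.$$
Take the scalar product with $e_i$ and use (10):
$$b_i\le\|\Pi'e_i\|+b_id_i\Big(\frac1{d_i+g}+\frac4g\|\Pi'e_i\|\Big)+\frac{\varepsilon'}g .$$
Thus $b_i\le Cg^{-2}(\|\Pi'e_i\|+\varepsilon)$. The $e_i$ are orthonormal, so $\sum_i\|\Pi'e_i\|^2\le2N$. Since $|T|\varepsilon^2\le1$, this proves (9).

*Step 4: double counting.* By (8) and (9),
$$|\mathcal A|=\sum_{x\in\mathcal A}\sum_{i\in T}\|P_iv_x\|^2\le\frac{C|T|\varepsilon}g|\mathcal A|+\frac{CN}{g^4}|\mathcal A^c|.$$
For small $c_1$ the first coefficient is at most $\frac12$. The Claim follows. ∎

## 4. The initial scale

Fix
$$\nu=8d+121,\qquad\alpha=3\nu,\qquad\beta=\alpha^2d+3.$$
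Let $\ell_0$ be a large integer, and put
$$g=\ell_0^{-1/10},\qquad I_1=[E_*-e^{-\ell_0},E_*+e^{-\ell_0}].$$
Until §7, the constants $c,C$ do not depend on $\ell_0$.

**Definition.** A lattice point $p$ is *$(L,m,E)$-good* if, for all $\psi\in H^1_{\rm loc}$,
$$\|\psi\|_p\le e^{\sqrt L}\|(H_\omega-E)\psi\|_{p,L}+e^{-mL}\|\psi\|_{p,L}.$$
Otherwise it is *bad*. A site $i$ is *$(L,E)$-free* if, for all $\psi\in H^1_{\rm loc}$,
$$\|\psi\|_{i,2}\le e^{\sqrt L}\|(H'-E)\psi\|_{i,L}+e^{-L^{2/3}}\|\psi\|_{i,L}$$
for every $H'$ obtained by replacing $\lambda_i$ with a value in $[\lambda_--g,\lambda_++g]$.

These conditions depend only on the sites within distance $L+2$, and freeness of $i$ does not depend on $\lambda_i$. They are closed conditions on the variables, hence measurable. We use the same definitions on tori much larger than the scale, where they have the same probabilities.

**Proposition 4.** *Let $\ell_0$ be large and $E\in I_1$. Then $0$ is $(\ell_0,g,E)$-good with probability at least $1-\ell_0^{-\beta}$. In case (A), it is $(\ell_0,E)$-free with probability at least $3/4$.*

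*Proof.* Work on $\mathbb T_L$ with $L=\ell_0$. Put
$$M=\log L,\qquad\delta=L^{-1/20},\qquad\eta=e^{-M^7},\qquad w=M^8,\qquad R=M^{1/4}.$$
Write $H^L=H_+-Y$, where $Y=\sum y_iu_i$ and $y_i=\lambda_+-\lambda_i\ge0$. We define *holes* and an event $\Omega_1$ as follows.

* In case (A), call $i\neq0$ *active* if $y_i\ge c_0$. A hole is a lattice point with no active site within distance $R$. The event $\Omega_1$ is that every lattice point has an active site within distance $M^2$.
* In case (B), a hole is a site with $y_i<\sqrt\delta$. The event $\Omega_1$ is that $y_i\ge e^{-M^2}$ for all $i$.

In both cases $\mathbb P(\Omega_1^c)\le CL^de^{-cM^2}$. A given point is a hole with probability at most $q$, where $q=e^{-cR}$ in case (A) and $q=C\delta^{\kappa/2}$ in case (B). In both cases $w^dq\to0$ as $L\to\infty$.

Let $G\subset\mathbb T_L$ be the set of points at distance at least $w$ from all holes.

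*Step 1: moving the spectrum away from $E_*$.* Assume $\Omega_1$. Let $\psi$ be a normalized eigenfunction of the allowed operator $H_+-s(Y-\delta\chi_G)$, $0\le s\le1$, with eigenvalue $E'\in I_0$. We claim
$$\langle Y\rangle\ge4\eta,\qquad\delta\|\chi_G\psi\|^2\le\tfrac12\langle Y\rangle+\eta. \tag{11}$$

In case (A), the first bound follows from (5) with radius $M^2$. If the cell of $p$ meets $G$, we can iterate (3) $\lceil M^7\rceil$ times, with radius $R$ and $\tau=1$, without reaching a hole. This gives
$$\|\psi\|_p\le2e^{R^3}\max_{i\text{ active},\ |i-p|\le w}\|u_i^{1/2}\psi\|+\eta.$$
Thus $\|\chi_G\psi\|^2\le Cw^de^{2R^3}\langle Y\rangle+CL^d\eta^2$. The second bound follows, because $w^de^{2R^3}=L^{o(1)}$.

In case (B), we have
$$\psi=-(H_0-E')^{-1}\Big(\sum_it_iu_i+s\delta\chi_G\Big)\psi,\qquad|t_i|\le C.$$
The supports of the $u_i$ have bounded overlap. So for any set $Z$ of sites,
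$$\Big\|\sum_{i\in Z}t_iu_i\psi\Big\|^2\le C\sum_{i\in Z}\langle u_i\rangle. \tag{12}$$
It follows that $\sum_i\langle u_i\rangle\ge c$, which gives the first bound.

Conjugating $H_0$ by $\exp(c\operatorname{dist}(\cdot,G))$ changes it by an operator of norm $O(c)$. This gives the Combes–Thomas bound $Ce^{-cw}$ for $(H_0-E')^{-1}$ between $G$ and the supports of the $u_i$ at holes. Applying (12) to the other sites, we get
$$\|\chi_G\psi\|\le C\delta^{-1/4}\langle Y\rangle^{1/2}+Ce^{-cw}+C\delta\|\chi_G\psi\|.$$
This implies the second bound.

By (11), $\langle Y-\delta\chi_G\rangle\ge\eta$. So the top eigenvalue $E_1$, which starts at or below $E_*$, decreases in $s$ at speed at least $\eta$ whenever it lies in $I_0$. Hence $E_1(H^L+\delta\chi_G)\le E_*-\eta$.

By monotonicity, the same bound holds for $H^L+s\chi_G$ with $|s|\le\delta$. By (2), the resolvent $\mathcal R=(H^L-E_*)^{-1}$ therefore satisfies
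$$\|\mathcal R\|\le\eta^{-1},\qquad\|\chi_G\mathcal R\chi_G\|\le\delta^{-1}.$$
Let $B=\chi_GB\chi_G$ have norm at most $\delta/2$; it need not be self-adjoint. Then
$$(H^L+B-E_*)^{-1}=\mathcal R-\mathcal RB(1+\chi_G\mathcal R\chi_GB)^{-1}\chi_G\mathcal R\quad\text{has norm at most }2\eta^{-2}. \tag{13}$$

*Step 2: a weight that is constant near holes.* Let $\Omega_2$ be the event that every path whose endpoints are at distance at least $M^{11}$ contains a point at distance at least $w+1$ from all holes.

Suppose a path violates this. Starting at its initial point, repeatedly pass to the last point of the path at distance $5w$ from the current point. This produces $k=\lceil M^2\rceil$ points at mutual distances at least $5w$. Near them lie $k$ holes with mutual distances at least $2w$ and consecutive distances at most $8w$. The events that such separated points are holes are independent. Therefore
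$$\mathbb P(\Omega_2^c)\le CL^d(Cw^dq)^k\le CL^de^{-M^2}.$$

Assume $\Omega_2$. Let $F(x)$ be the infimum, over rectifiable paths from $x$ to $\mathbb T_L\setminus\Lambda_{L/2}$, of the length of the part of the path in $G$. Then $F$ is $1$-Lipschitz, vanishes outside $\Lambda_{L/2}$, and is locally constant outside $G$.

Each piece of a path whose endpoints are at distance $M^{11}$ spends length at least $1$ in $G$. So $F\ge F_0:=cL/M^{11}$ on $\Lambda_2$. Replace $F$ by $\min(F,F_0)$.

*Step 3: decay.* For small $c$, conjugation by $e^{c\delta F}$ adds to $H^L$ a potential supported in $G$, of norm at most $\delta/4$. By (13),
$$\|e^{c\delta F}\phi\|\le2\eta^{-2}\|e^{c\delta F}(H^L-E_*)\phi\|\qquad(\phi\in H^1(\mathbb T_L)).$$
Take $\phi=\theta\psi$, where the cutoff $\theta$ equals $1$ on $\Lambda_{L/2}$ and is supported in $\Lambda_{L-2}$. For $E\in I_1$ we get
$$\begin{aligned}\|\psi\|_{0,2}&\le2\eta^{-2}\Big(\|(H_\omega-E)\psi\|_{0,L}+(e^{-L}+Ce^{-c\delta F_0})\|\psi\|_{0,L}\Big)\\&\le e^{\sqrt L}\|(H_\omega-E)\psi\|_{0,L}+e^{-L^{9/10}}\|\psi\|_{0,L}.\end{aligned}$$
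So $0$ is good on $\Omega_1\cap\Omega_2$, an event of probability at least $1-L^{-\beta}$.

In case (A), this event and the set $G$ do not depend on $\lambda_0$. The argument therefore applies to every $\lambda_0\in[\lambda_-,\lambda_+]$. If moreover $\Lambda_2\subset G$, we can include in $B$ an additional term $su_0$ with $|s|\le g$, since $g\|u\|_\infty\le\delta/4$. Then $0$ is free. Finally, $\mathbb P(\Lambda_2\not\subset G)\le Cw^dq\to0$. ∎

## 5. The Wegner estimate

Throughout §§5–6, $\ell_0$ is sufficiently large, $\ell$ and $L$ are integers, and
$$\ell\ge\ell_0,\qquad\ell^\alpha\le L\le\ell^{\alpha^2},\qquad g/2\le m\le g.$$
The induction hypothesis is the following.

> $\mathbf H(\ell,m)$: For each $E\in I_1$, the origin is $(\ell,m,E)$-good with probability at least $1-\ell^{-\beta}$. In case (A), it is also $(\ell,E)$-free with probability at least $1/2$.

Call a set of lattice points *sparse* if it is covered by fewer than $\ell$ cubes of radius $3\ell$. A set that is not sparse contains $\ell$ points at mutual distances greater than $3\ell$.

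Suppose each of $(2L+1)^d$ points is marked with probability at most $2\ell^{-\beta}$, and each mark depends only on the sites within distance $\ell+2$. Then
$$\mathbb P(\text{the marked set is not sparse})\le\big(2(2L+1)^d\ell^{-\beta}\big)^\ell\le\ell^{-\ell}. \tag{14}$$

**Lemma 5.** *Obtain $H'$ by giving arbitrary values in $[\lambda_--g,\lambda_++g]$ to the couplings on a $10\ell$-separated set of $(\ell,E)$-free sites. If $p$ was $(\ell,m,E)$-good before this change, then*
$$\|\psi\|_p\le e^{3\sqrt\ell}\|(H'-E)\psi\|_{p,3\ell}+e^{-\sqrt\ell}\|\psi\|_{p,3\ell}.$$

*Proof.* At most one changed site $i$ affects $\Lambda_\ell(p)$. For the original operator $H$ we thus have
$$\|(H-E)\psi\|_{p,\ell}\le\|(H'-E)\psi\|_{p,\ell}+C\|\psi\|_{i,2}.$$
Bound the last term using freeness, and insert the result in the definition of goodness. ∎

**Proposition 6.** *If $\mathbf H(\ell,m)$ holds, then for every $E\in I_1$,*
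$$\mathbb P\big(\operatorname{dist}(E,\sigma(H^L))\le2e^{-\ell^\nu}\big)\le e^{-2\ell}.$$

*Proof in case (B).* We use Stollmann's argument [St]. Fix the $\xi_i$. By (12) and $\operatorname{dist}(I_0,\sigma(H_0))\ge3\gamma$, normalized eigenfunctions with eigenvalue in $I_0$ satisfy $\sum_i\langle u_i\rangle\ge c$.

Shifting all couplings by $\pm h$, with $h=Ce^{-\ell^\nu}$, therefore gives
$$\mathbb P\big(|E_k(\lambda)-E|\le2e^{-\ell^\nu}\big)\le\mathbb P\big(E_k(\lambda+h)>E\big)-\mathbb P\big(E_k(\lambda-h)>E\big).$$
Telescope the right side, changing one coordinate at a time. By monotonicity, each difference is at most the largest $\mu$-measure of an interval of length $2h$. By Lemma 1, only indices $k\le CL^d$ matter. The total probability is at most $CL^{2d}h^\kappa\le e^{-2\ell}$. ∎

*Proof in case (A).* We verify the hypotheses of Proposition 3 with
$$\varepsilon=e^{-\ell},\qquad N=\ell^{d+2},\qquad J=\ell^{2d+11},\qquad\eta=\exp(-\ell^{\nu-1}).$$
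Also put $R=\ell^3$, $w=\ell^{17}$ and $R_1=\ell^2Jw$. Then $\eta=\exp(-R_1^4)$.

*Step 1: conditioning.* Fix a maximal $10\ell$-separated set of sites of $\mathbb T_L$, called *candidates*. Generate the coupling at each candidate by taking two independent samples of $\mu$ and selecting one with a fair coin.

A candidate is *usable* if it is $(\ell,E)$-free and its two samples differ by at least $c_0$. A lattice point is a *defect* if it is $(\ell,m,E)$-bad for some outcome of the coins. Neither property depends on the coins.

At most one coin affects whether a given point is good. So a point is a defect with probability at most $2\ell^{-\beta}$, and (14) applies.

Candidates are usable independently, each with probability at least $c$. Every lattice point has at least $c\ell^2$ candidates within distance $R$.

Hence, outside an event of probability at most $\ell^{-\ell}+CL^de^{-c\ell^2}$, the defects are sparse and every lattice point has a usable site within distance $R$. Condition on such an outcome of all variables other than the coins.

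Let $\mathcal B$ consist of the defects and the origin, and let $\rho(p)=\operatorname{dist}(p,\mathcal B)$. Define
$$T_j=\{i\text{ usable}:\rho(i)\ge jw\},\qquad 1\le j\le J+1.$$
Condition also on the coins outside $T_1$. Let $t\in Q$, and let $\psi$ be a normalized eigenfunction of $H(t)$ with eigenvalue within $\varepsilon$ of $E$. Put
$$a(r)=\max_{\rho(p)\ge r}\|\psi\|_p,\qquad b_j=\langle W_j\rangle^{1/2}.$$

*Step 2: upper bounds.* By Lemma 5,
$$\|\psi\|_p\le2e^{-\sqrt\ell}\|\psi\|_{p,3\ell}\qquad(p\notin\mathcal B).$$
So at least half of $\|\psi\|^2$ lies in the cells of $\mathcal B$. By Lemma 1, the number of eigenvalues in $[E-\varepsilon,E+\varepsilon]$ is at most $C|\mathcal B|\le C\ell^{d+1}\le N$.

We also have
$$a(r+3\ell)\le e^{-1}a(r)\quad(r\ge0),\qquad b_j^2\le CL^da(jw-2)^2. \tag{15}$$
In particular, $b_1^2\le\varepsilon^2$.

*Step 3: the lower bound.* Let $p_0$ be any lattice point. The set $\mathcal B$ is covered by $\ell$ cubes of radius $3\ell$. So a coordinate line through $p_0$ contains at most $3\ell Jw$ lattice points with $\rho<(J+2)w$.

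There is therefore a point with $\rho\ge(J+2)w$ within distance $3\ell Jw$ of $p_0$. A usable site within distance $R$ of that point belongs to $T_{J+1}$ and lies within distance $R_1$ of $p_0$. In particular, $T_{J+1}\ne\emptyset$.

Choosing $p_0$ to maximize $\|\psi\|_p$ and applying (5), we obtain
$$b_j^2\ge b_{J+1}^2\ge\eta.$$

*Step 4: separation of the shells.* Let $r\ge jw$. Every $p$ with $\rho(p)\ge r+R^2$ has a site of $T_j$ within distance $R$. So (3) gives
$$a(r+R^2)\le e^{R^3\tau}b_j+e^{-\tau}a(r)\qquad(\tau\ge1).$$
Suppose $a(r)\le e^hb_j$ with $h\ge4R^3$. Choosing $\tau=h/(2R^3)\ge2$, we get
$$a(r+R^2)\le2e^{h-\tau}b_j\le\exp\Big(h\Big(1-\frac1{4R^3}\Big)\Big)b_j.$$
By Step 3, we may start at $r=jw$ with $h=R_1^4$. After $O(R^3\log R_1)\le\ell^{10}$ steps, $h$ has fallen below $4R^3$. Each step advances $r$ by $\ell^6$. Thus
$$a(jw+\ell^{16})\le e^{4\ell^9}b_j.$$
Now apply (15) across the rest of the shell, whose width is $w=\ell^{17}$:
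$$b_{j+1}^2\le CL^d\exp(8\ell^9-\ell^{15})\,b_j^2\le\varepsilon b_j^2.$$

This proves (6). Also $|T_1|\varepsilon\le c_1g$ and $g\eta/2\ge2e^{-\ell^\nu}$, because $g\ge1/\ell$. Proposition 3 bounds the conditional probability by $N\exp(-c_1\ell^3)$. Adding the exceptional probability from Step 1 gives at most $e^{-2\ell}$. ∎

## 6. The induction

**Lemma 7.** *Suppose the $(\ell,m,E)$-bad points in $\Lambda_L$ form a sparse set. Let $|E'-E|\le e^{-2\ell}$ and $\operatorname{dist}(E',\sigma(H^L))\ge e^{-\ell^\nu}$. Then $0$ is $(L,m-\ell^{-1/2},E')$-good.*

*Proof.* Given $\psi$, put
$$f=\|(H_\omega-E')\psi\|_{0,L},\qquad\bar m=m-\tfrac12\ell^{-1/2},\qquad D=\ell^{\nu+4}.$$
At a good point with $|p|\le L-\ell$,
$$\|\psi\|_p\le e^{\sqrt\ell}f+e^{-1-\bar m\ell}\max_{|q-p|\le\ell}\|\psi\|_q. \tag{16}$$

Now let $p$ be any lattice point with $|p|\le L-D$. By sparseness, there is an integer $r\in[1,D/2]$ such that no bad point of $\Lambda_L$ lies within distance $\ell^{\nu+2}$ of $\{q:|q-p|=r\}$. Iterating (16) $\ell^{\nu+1}$ times gives, for $|q-p|=r$,
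$$\|\psi\|_q\le2e^{\sqrt\ell}f+e^{-\ell^{\nu+1}}\max_{|q'-p|\le D}\|\psi\|_{q'}.$$
Take a cutoff $\theta$ equal to $1$ on $\Lambda_{r-1}(p)$, supported in $\Lambda_r(p)$, with $|\nabla\theta|\le C$. Then $\|\theta\psi\|\le e^{\ell^\nu}\|(H_\omega-E')\theta\psi\|$. The previous bound controls the commutator term, and we obtain
$$\|\psi\|_p\le e^{2\ell^\nu}f+e^{-1}\max_{|q-p|\le D}\|\psi\|_q. \tag{17}$$

Let $h(r)$ be $\bar m$ times the measure of the set of $s\in[0,r]$ such that $|s-|q||>D$ for every bad $q\in\Lambda_L$. This function is $\bar m$-Lipschitz, and it is constant within distance $D$ of each bad radius. Sparseness gives $h(L-D)\ge\bar mL-\ell^{\nu+6}$.

Consider $\Phi=\max_{|p|\le L}e^{-h(|p|)}\|\psi\|_p$.

* If the maximum is attained with $|p|>L-D$, then $\Phi\le e^{-h(L-D)}\|\psi\|_{0,L}$.
* Otherwise, use (16) if $p$ is good and (17) if $p$ is bad. Both give $\Phi\le e^{2\ell^\nu}f+\Phi/e$.

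Hence
$$\|\psi\|_0\le2e^{2\ell^\nu}f+e^{-\bar mL+\ell^{\nu+6}}\|\psi\|_{0,L}.$$
Since $L\ge\ell^{3\nu}$, this is the assertion. ∎

**Proposition 8.** *Let $m_*=g/2$, let $\zeta_0=\alpha^{-2}$, and let $I$ be the open middle half of $I_1$. For all large $L$:*

*(a) For each $E\in I$, the origin is $(L,m_*,E)$-good with probability at least $1-e^{-L^{\zeta_0}}$.*

*(b) Let $|x-y|>2L$. With probability at least $1-e^{-L^{\zeta_0}}$, for every $E\in I$ at least one of $x,y$ is $(L,m_*,E)$-good.*

*Proof.* Put $\ell_{k+1}=\ell_k^\alpha$, $m_0=g$ and $m_{k+1}=m_k-\ell_k^{-1/2}$. For large $\ell_0$, all $m_k\ge m_*$. We prove $\mathbf H(\ell_k,m_k)$ by induction, starting from Proposition 4.

Assume it holds for $\ell=\ell_k$, and let $\ell^\alpha\le L\le\ell^{\alpha^2}$. By (14), Proposition 6 and Lemma 7,
$$\mathbb P\big(0\text{ is }(L,m_{k+1},E)\text{-bad}\big)\le\ell^{-\ell}+e^{-2\ell}\le e^{-\ell}\le L^{-\beta}. \tag{18}$$

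In case (A), suppose that $0$ is $(\ell,E)$-free and that all points of $\Lambda_L$ are $(\ell,m_k,E)$-good. Change $\lambda_0$ to any value in $[\lambda_--g,\lambda_++g]$. Iterating Lemma 5 about $L/(3\ell)$ times gives
$$\|\psi\|_{0,2}\le Ce^{3\sqrt\ell}\|(H'-E)\psi\|_{0,L}+Ce^{-L/(4\ell)}\|\psi\|_{0,L}.$$
So $0$ is $(L,E)$-free. The probability of not being free therefore increases by at most $(2L+1)^d\ell^{-\beta}\le1/\ell$. It always stays below $\frac14+\sum_k\ell_k^{-1}<\frac12$.

This completes the induction. Every $L\ge\ell_1$ lies in some interval $[\ell_k^\alpha,\ell_k^{\alpha^2}]$, and then $\ell=\ell_k\ge L^{\zeta_0}$. Thus (18) proves (a).

For (b), take an $e^{-2\ell}$-net in $I_1$. By (14), the bad points in $\Lambda_L(x)$ and in $\Lambda_L(y)$ are sparse at every net energy, except with probability $Ce^{2\ell}\ell^{-\ell}$.

The torus operators centered at $x$ and $y$ are independent. The first has at most $CL^d$ eigenvalues in $I_1$. Condition on it, and apply Proposition 6 to the second at each of these eigenvalues. Except with probability $CL^de^{-2\ell}$, no $E\in I$ is within $e^{-\ell^\nu}$ of both spectra.

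Lemma 7 now proves (b), since the two exceptional probabilities sum to at most $e^{-\ell}$. ∎

## 7. Proof of the Theorem

We showed in §2 that $E_*\in\Sigma$. Fix any $\zeta\in(0,\zeta_0)$.

Let $\Delta\subset I$ be a Borel set of diameter at most $e^{-2L}$, and suppose $x$ is $(L,m_*,E)$-good for some $E\in\Delta$. Apply the definition of goodness to an orthonormal basis of $\operatorname{Ran}P_\omega(\Delta)$. Since
$$\|\chi_{\Lambda_L(x)}(H_\omega-E)P_\omega(\Delta)\|_{\rm HS}\le e^{-2L}\|\chi_{\Lambda_L(x)}P_\omega(\Delta)\|_{\rm HS},$$
Minkowski's inequality gives
$$\|\chi_xP_\omega(\Delta)\|_{\rm HS}\le2e^{-m_*L}\|\chi_{\Lambda_L(x)}P_\omega(\Delta)\|_{\rm HS}. \tag{19}$$

**Part 3.** Take $L=\lfloor\frac12|\log\varepsilon|\rfloor$. Lemma 1, Proposition 8(a) and (19) bound the expected trace by $CL^de^{-2m_*L}+Ce^{-L^{\zeta_0}}$, as required. By translation invariance, $E_*$ is then almost surely not an eigenvalue. So it is not isolated in $\Sigma$.

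**Part 2.** Lemma 1 covers bounded $|x-y|$. Otherwise put $L=\lfloor|x-y|/3\rfloor$.

Let $I_x$ be the relatively closed set of $E\in I$ at which $x$ is $(L,m_*,E)$-good. Partition $I_x$ into finitely many Borel sets of diameter at most $e^{-2L}$, and sum the squares of (19). By Lemma 1,
$$\|\chi_xP_\omega(I_x)\|_{\rm HS}^2\le CL^de^{-2m_*L}.$$
On the event of Proposition 8(b) we have $I=I_x\cup I_y$. So for $|f|\le1$,
$$\|\chi_xf(H_\omega)P_\omega(I)\chi_y\|_{\rm HS}\le\|\chi_xP_\omega(I_x)\|_{\rm HS}+\|\chi_yP_\omega(I_y)\|_{\rm HS}.$$
On the complementary event, use Lemma 1. This proves the kernel bound. Summing it against powers of $|x|$ gives the moment bounds.

**Part 1.** Almost surely, $\sup_t\||x|e^{-\mathrm itH_\omega}P_\omega(I)\chi_y\|<\infty$ for every $y$. Since $\chi_{\Lambda_r}(H_\omega-\mathrm i)^{-1}$ is compact, the RAGE theorem excludes continuous spectrum in $I$.

By Borel–Cantelli, the following holds almost surely: for each $x$, the event of Proposition 8(b) with $L=\lfloor|x-y|/3\rfloor$ occurs for all but finitely many $y$.

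Let $\psi$ be a normalized eigenfunction with eigenvalue $E\in I$, and choose $x$ with $\|\psi\|_x>0$. For large $L$, the point $x$ is not $(L,m_*,E)$-good. Hence every sufficiently distant $y$ is good, and
$$\|\psi\|_y\le e^{-m_*\lfloor|x-y|/3\rfloor}.\qquad∎$$
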